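# Opposites Attract: Bipartite Matching With Delays Is $(\log m)^{1/2+o(1)}$-Competitive

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online Min-cost Bipartite Perfect Matching with Delays (MBPMD), $m$ positive and $m$ negative requests arrive over time in a metric space. An algorithm pairs requests of opposite signs and pays for distances and waiting times. The best known competitive ratio is $O(\log m)$, while the best lower bound, $\Omega(\sqrt{\log m/\log\log m})$, dates from 2017.

We show that the lower bound has the right exponent. For every $\varepsilon>0$, we give a randomized $O(\log^{1/2+\varepsilon}m)$-competitive algorithm for arbitrary metric spaces. It needs no prior knowledge of the space or of $m$. Consequently, bipartite matching with delays is strictly easier than its non-bipartite counterpart, whose ratio is $\Omega(\log m/\log\log m)$.

## 1 Introduction

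Think of a dispatcher who assigns drivers to passengers. Both appear unpredictably, and an assignment cannot be withdrawn. Waiting may bring a closer driver, but it costs everybody who waits. We determine, up to lower-order factors, how much such a dispatcher must lose by not knowing the future.

### 1.1 Problem definition

The input consists of $2m$ requests. Request $p$ has a location in a metric space, an arrival time $t_p$ and a sign $x(p)\in\{-1,1\}$. The signs sum to zero. When $p$ arrives, the algorithm learns its sign and its distances to the earlier requests. Matching requests $p,q$ of opposite signs at time $t\ge t_p,t_q$ costs $\mathrm{dist}(p,q)+(t-t_p)+(t-t_q)$. All requests have to be matched.

The offline optimum OPT is the least weight of a perfect matching between the two signs in the time-augmented metric
$$D(p,q)=\mathrm{dist}(p,q)+|t_p-t_q|.$$
A randomized algorithm is $R$-competitive if its expected cost on every fixed input is at most $R\cdot\mathrm{OPT}$.

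### 1.2 Previous work

Emek, Kutten and Wattenhofer [12] introduced the non-bipartite problem. On an $N$-point space known in advance, both variants have randomized $O(\log N)$-competitive algorithms [3, 5]. Ashlagi et al. [3] proved randomized lower bounds of $\Omega(\log N/\log\log N)$ for the non-bipartite variant and $\Omega(\sqrt{\log N/\log\log N})$ for the bipartite one. Their inputs have $\Theta(N)$ requests, so both bounds hold with $m$ in place of $N$.

Bienkowski, Kraska and Schmidt [9] began the study of unknown metric spaces with a deterministic $O(m^{2.46})$-competitive non-bipartite algorithm. Ratios $O(m)$ [8] and $O(m^{0.59})$ [6] followed for both variants. The non-bipartite ratio then fell to $O(\log^5m)$ [11] and to $O(\log m)$ [2, 17]. The result closest to ours is Kuo's deterministic $O(\log m)$ bound for MBPMD [17].

### 1.3 Our contribution

**Theorem 1.** *For every $\varepsilon>0$, there is a randomized $O(\log^{1/2+\varepsilon}m)$-competitive algorithm for MBPMD that knows neither the metric space nor $m$ in advance.*

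Together with [3], this shows that the optimal randomized ratio is $(\log m)^{1/2+o(1)}$.

We first bound the ratio of a fractional relaxation by studying martingales of Lipschitz functions. We then round the fractional solution online, losing only an arbitrarily small power of $\log m$. The algorithm is computable, but it does not run in polynomial time.

### 1.4 Related work

Several of our tools come from elsewhere. The time-augmented metric is used in [6, 9]. Turning a sequence of revocable states into a matching is close to an argument of Deryckere and Umboh [10]. Our random partitions are Bartal's [7], and telescoping logarithms of volume ratios is familiar from Fakcharoenphol, Rao and Talwar [13].

Dimension reduction was first combined with Kirszbraun's theorem by Johnson and Lindenstrauss [15]. Repairing a function where it is steep is known as Lipschitz truncation [1]. The rounding uses concave flow costs as in Gilbert [14], improving cycles in the spirit of Raghvendra [19], and a standard way of combining online algorithms [4].

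## 2 Algorithm

Fix an integer $h\ge6$. Constants hidden in $O(\cdot)$ may depend on $h$. The algorithm maintains a bound $n$ on the number of requests, always larger than a sufficiently large constant $n_0(h)$. Put
$$\rho=\lceil\log_2n\rceil,\qquad B=\lceil\rho^{1/h}\rceil,$$
and let $r$ be the least integer with $\rho^r\ge n^3$. Then $r\le\rho$.

### 2.1 Tokens

A *token strategy* maintains an integer vector $P$ indexed by the requests that have arrived. The arrival of $p$ adds $x(p)$ to $P(p)$. At any time, the strategy may subtract one from $P(p)$ and add one to $P(q)$, paying $\mathrm{dist}(p,q)$. It also pays $\int\|P\|_1\,dt$.

**Observation 2.** *An online token strategy yields an online matching algorithm of no greater cost.*

*Proof.* Each request starts a trivial walk with a token of its sign at the free end. Each move creates a one-edge walk with opposite tokens at its ends. Opposite tokens at the same request cancel, and their walks are joined. When a walk connects two requests, we match them. Their distance is at most the length of the walk, and every waiting request has its own token. ∎

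### 2.2 The layered game

A *layered instance* has at most $n$ requests, signs $x$ that sum to zero, and an integer metric $d$. It also has nested partitions into *cells* of levels $0,\dots,r$. Level $0$ consists of singletons, level $r$ is the whole set, and a level-$j$ cell has diameter at most $\rho^j$. We write $V_j(p)$ for the level-$j$ cell of $p$.

The instance is revealed as a sequence of events of two kinds:

- A request *arrives*. It reveals its sign, its distances to earlier requests, and which cells it shares with them.
- A cell *closes*. This happens after all its requests have arrived and all its subcells have closed.

A *solution* is a sequence of real vectors $z_0=x,z_1,\dots,z_r=0$ indexed by requests. An online algorithm must output $z_j$ on a level-$j$ cell when that cell closes.

Let $\|v\|_V$ be the least cost $\sum_e d(e)|f_e|$ of a flow $f$ inside $V$ whose boundary $\partial f$ equals $v$ on $V$. It is infinite if no such flow exists. By duality, it is the supremum of $\sum_{p\in V}v(p)\varphi(p)$ over $1$-Lipschitz functions $\varphi$. An integral $v$ has an integral optimal flow. Define
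$$\mathrm{move}(z)=\sum_{j=1}^r\ \sum_{V\text{ of level }j}\|z_{j-1}-z_j\|_V,\qquad
\mathrm{cost}_k(z)=\mathrm{move}(z)+\sum_{j=1}^r\rho^{j-k}\|z_j\|_1 .$$

For a perfect matching $M$ between the signs, let $z^M_j$ be $x$ restricted to the requests whose partners lie in a different level-$j$ cell. Our benchmark is
$$\mathrm{opt}=\min_M\Big(d(M)+\sum_{j=1}^r\rho^{j-2}\|z^M_j\|_1\Big).$$

### 2.3 A single run

A *run* with parameters $(n,G)$ is meant for inputs with at most $n$ requests and $\mathrm{OPT}\le G$. It measures time and distance in units of $G/n$, and sets $d(p,q)=1+\lceil D(p,q)\rceil$ for $p\ne q$.

**Building cells.** For each $j=1,\dots,r$, every request draws an exponential radius with mean $\rho^j/(20\ln n)$, capped at $\rho^j/2$. The *$j$-center* of $p$ is the earliest request whose ball contains $p$. Two requests share a level-$j$ cell if their centers agree at all levels $j,\dots,r$.

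A level-$j$ cell closes $\rho^j/2$ after its $j$-center arrives, or just before its parent closes, whichever is earlier. No later request could belong to it. Level-$0$ cells close on arrival.

**Playing the game.** Each level-$r$ cell is a separate layered instance. On it we compute a fractional solution $z$, round it to a half-integral solution $z'$, and round that to an integral solution $z''$. These steps are given in Sections 3.2–3.4. The run aborts if the events stop being a prefix of a layered instance.

**Moving tokens.** This is also done separately for each level-$r$ cell. Split time into nested windows of lengths $2^i$, $i\ge0$, with a uniformly random shift. Let $T_i(p)$ be $2^i$ plus the end of the length-$2^i$ window containing $t_p$. Let $j(i)$ be the largest $j$ with $\rho^j\le2^i$. We stop at the first $i$ with $j(i)=r$.

On the set $W$ of requests of each length-$2^i$ window, let $Y_i$ be an integral vector minimizing
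$$\|z''_{j(i)}-Y_i\|_W+2^i\sum_{p\in W}|Y_i(p)|. \tag{1}$$
Put $Y_{-1}=x$ and $j(-1)=0$. Step $i$ applies the optimal integral flows for
$$Y_{i-1}\ \to\ z''_{j(i-1)}\ \to\ z''_{j(i)}\ \to\ Y_i .$$
A unit of flow between $p$ and $q$ is moved at time $\min\{T_i(p),T_i(q)\}$. All cells needed to compute it have closed by then.

### 2.4 Guessing the parameters

Opposite requests with $D(p,q)=0$ are matched at once and ignored, which does not change OPT. Let $g(t)$ be the least cost of a partial matching of the requests seen by time $t$, where a pair pays $D$ and an unmatched request $p$ pays $t-t_p$. This function is continuous, non-decreasing and at most OPT.

The algorithm is idle until $g(t)\ge D(p,q)$ for some opposite pair that has arrived. From then on:

- $G$ is the least power of two greater than $g(t)$;
- $n$ is the least number of the form $2^{2^s}$ that exceeds both $n_0$ and twice the number of requests so far.

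An *epoch* is a maximal period with constant $(n,G)$. At its start, we simulate a fresh run from time zero. We discard the run as soon as it aborts or is about to exceed cost $R(n)G$, where $R(n)$ is given in Lemma 14. We then try again with new random bits. Whenever a new run is adopted, we undo the moves of the previous one and copy those of the new one.

## 3 Analysis

### 3.1 Outline of the analysis

The proof rests on three lemmas about the layered game.

**Lemma 3.** *A deterministic online algorithm computes a solution $z$ with $\mathrm{cost}_3(z)=O(B^4\sqrt\rho)\cdot\mathrm{opt}$.*

**Lemma 4.** *Any solution $z$ can be turned online into a random half-integral solution $z'$ with $\mathbb E\,\mathrm{cost}_{608}(z')\le(\log\rho)^{O(1)}\mathrm{cost}_3(z)$.*

**Lemma 5.** *For constant $k$, any half-integral solution $z'$ can be turned online into a random integral solution $z''$ with $\mathbb E\,\mathrm{cost}_{k+2}(z'')\le B(\log\rho)^{O(1)}\mathrm{cost}_k(z')$.*

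The square root arises in Lemma 3. A dual solution is a sum of $r$ Lipschitz martingale differences, so its slope on a fixed pair is about $\sqrt r$. However, the offline matching picks its pairs with hindsight, and a union bound over pairs would lose another $\sqrt{\log n}$. We avoid this by perturbing the dual so that it has few degrees of freedom near each point.

The three proofs are independent, and their auxiliary notation is local.

### 3.2 Cost of the fractional solution

We write $\mathrm{Lip}(f|U)$ for the Lipschitz constant of $f$ on $U$. The perturbation comes from the following lemma, proved in Section 4.

**Lemma 6.** *Let $V$ be a metric space with at most $n$ points. Let $\Psi$ be a random function on $V$, over a finite probability space, with $\|\Psi(p)-\Psi(q)\|_{L^2}\le\sigma d(p,q)$. Let $u>0$, and let*
$$1+\log_2\frac{|V|}{|\mathrm{Ball}(p,u)|}\le k(p)\le1+\rho .$$
*Then there is a random function $\Psi'$, whose values are deterministic linear combinations of the values of $\Psi$, such that for all $p,q$:*

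1. $\|\Psi'(p)-\Psi'(q)\|_{L^2}=O(\sigma\log\rho)\,d(p,q)$;
2. $\|\Psi'(p)-\Psi(p)\|_{L^2}=O(\sigma u)$;
3. $\big\|\mathrm{Lip}\big(\Psi'\,|\,\mathrm{Ball}(p,u/\sqrt{k(p)})\big)\big\|_{L^2}=O(\sigma\sqrt{k(p)})$.

**Duality.** There are finitely many layered instances. An online algorithm is thus a finite table of real vectors, and its cost is convex and piecewise linear in that table. By the minimax theorem, it suffices to fix a distribution over instances and bound the least expected $\mathrm{cost}_3$ of an online algorithm. Call this value $Q$.

For a random function $f$ on the requests, let $(E_jf)(p)$ be the expectation of $f(p)$ given all events up to the closing of $V_j(p)$. For $j\ge r$, $E_j$ is the identity. We call $f$ *$j$-adapted* if $E_jf=f$. In that case $\mathbb E\langle f,f'\rangle=\mathbb E\langle f,E_jf'\rangle$ for every $f'$. A solution is online exactly when each $z_j$ is $j$-adapted.

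Write every norm $\|\cdot\|_V$ as a supremum and apply LP duality. We get $Q=\mathbb E\langle x,\varphi_1\rangle$ for some $j$-adapted functions $\varphi_j$, $1\le j\le r$. Each $\varphi_j$ is $1$-Lipschitz on level-$j$ cells, and
$$|E_j\varphi_{j+1}-\varphi_j|\le\rho^{j-3}\qquad(1\le j<r).$$
Let $\psi_j=\varphi_{j+1}-E_j\varphi_{j+1}$ for $1\le j<r$, and $\psi_j=0$ otherwise. This function is $2$-Lipschitz on level-$j$ cells, is $(j+1)$-adapted, and satisfies $E_j\psi_j=0$.

Take any solution $z$, not necessarily online, and put $y_j=x-z_j$. Summation by parts gives
$$\langle x,\varphi_1\rangle=\sum_{j=1}^r\langle z_{j-1}-z_j,\varphi_j\rangle+\sum_{j=1}^{r-1}\langle z_j,\varphi_j-E_j\varphi_{j+1}-\psi_j\rangle .$$
Since $\mathbb E\langle x,\psi_j\rangle=0$, we obtain
$$Q\le\mathbb E\,\mathrm{cost}_3(z)+\mathbb E\sum_j\langle y_j,\psi_j\rangle. \tag{2}$$

**Blocks.** For each $l\ge0$ with $L=\lceil\sqrt\rho\,\rceil B^l\le\rho$, the *blocks of tier $l$* are the intervals $I=[a,a+L)$, where $a\in[0,r)$ is a multiple of $L$. There are $O(1)$ tiers. The *children* of $I$ are the at most $B$ blocks of the preceding tier inside it. Below, $a$ and $L$ always refer to the block $I$.

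The *window* of $I$ is $W(I)=[a-(B+1)L,\,a-BL)$, and its *range* is $[a-(B+2)L,\,a+L)$. The window of a child lies below $a$. The range of a child lies inside the range of $I$ and above $W(I)$. Cells of negative levels are singletons.

We define $\Psi_I$ and $\Phi_I$ by induction on the tier. In tier $0$, let $\Psi_I=\sum_{j\in I}\psi_j$. In higher tiers, let $\Psi_I$ be the sum of $\Phi_{I'}$ over the children $I'$. For $t\in W(I)$, put
$$k_t(p)=1+\log_2\frac{|V_t(p)|}{|V_{t-4}(p)|},\qquad s_t(p)=\frac{\rho^{t-4}}{\sqrt{k_t(p)}} .$$
For each level-$t$ cell, condition on the events up to the closing of its level-$a$ ancestor. Apply Lemma 6 to $\Psi_I$ on that cell, with $u=\rho^{t-4}$ and $k=k_t$. Call the result $\Psi_{I,t}$, and set
$$c_{I,t}=\Psi_{I,t}-\Psi_I,\qquad \Phi_I=\Psi_I+\frac1L\sum_{t\in W(I)}c_{I,t}.$$

All these functions are $(a+L)$-adapted and vanish under $E_a$. The summands of $\Psi_I$ are therefore orthogonal. By induction, on every cell with level in $W(I)$, $\Psi_I$ satisfies the hypothesis of Lemma 6 with $\sigma=(\log\rho)^{O(1)}\sqrt L$.

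Let $Y_{I,t}(p)$ be the Lipschitz constant of $\Psi_{I,t}$ on the ball of radius $s_t(p)$ around $p$ in $V_t(p)$. For large $n$, $B$ exceeds every fixed power of $\log\rho$. Hence, for $q\in V_t(p)$,
$$\begin{gathered}E_a\big(c_{I,t}(p)-c_{I,t}(q)\big)^2\le BL\,d(p,q)^2,\\
E_a\big(c_{I,t}(p)/s_t(p)\big)^2\le BL\,k_t(p),\qquad E_aY_{I,t}(p)^2\le BL\,k_t(p).\end{gathered} \tag{3}$$

**Failures.** Let $\lambda=B^2\sqrt\rho$, so that $2\lambda\le\rho$. A point $p$ is *$(I,t)$-tame* if $Y_{I,t}(p)\le\lambda L$ and $|c_{I,t}(p)|\le\lambda L\,s_t(p)$. Block $I$ *fails at the cell $V_s(p)$* if $s$ is the highest level at which one of the following holds:

- **(F1)** $s=\max W(I)$ and $\mathrm{Lip}(\Psi_I|V_s(p))>\lambda$.
- **(F2)** $s+5\in W(I)$ and $\sum_{t\in W(I),\,t\ge s+5}\mathrm{Lip}(\Psi_{I,t}|V_{t-5}(p))>\lambda L$.
- **(F3)** $s+5\in W(I)$ and $V_s(p)$ has no $(I,s+5)$-tame point.

Put $H_I(p)=\sum_{t\in W(I)}k_t(p)$. The cell $V_{t-5}(p)$ lies within distance $s_t(p)/2$ of $p$. By (3), the average of $Y_{I,t}(p)$ over $t$ has conditional second moment at most $BH_I(p)$.

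We apply Chebyshev's inequality to these averages for the children in (F1), to the average for $I$ in (F2), and to (3) in (F3). Under $E_a$, the probability that $I$ fails at some cell containing $p$ is then at most
$$\delta_I(p)=\lambda^{-2}\Big(3BH_I(p)+B^2\sum_{I'\text{ child of }I}H_{I'}(p)\Big).$$
The function $\delta_I$ is $a$-adapted. Windows of one tier are disjoint, so the logarithms telescope and $\sum_IH_I(p)=O(\rho)$. For large $n$, this gives
$$\sum_I\delta_I(p)\le1. \tag{4}$$

**Truncation.** We now replace $c_{I,t}$ by a function $\bar c_{I,t}$ that is always Lipschitz. On a level-$t$ cell $V$, let $\bar c_{I,t}=0$ if $I$ fails at $V$ or at an ancestor of $V$.

Otherwise, $\Psi_I$ is $\lambda$-Lipschitz on $V$. For a tame point $p$, the function $c_{I,t}$ is then $2\lambda L$-Lipschitz on the ball of radius $s_t(p)$. On the ball of half that radius, its absolute value is at most $2\lambda Ls_t(p)$.

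It follows that $c_{I,t}$ is $8\lambda L$-Lipschitz on the union of these half-balls. Indeed, take points in the half-balls of $p$ and $p'$, with $s_t(p)\ge s_t(p')$. Either both lie in the full ball of $p$, or they are at least $s_t(p)/2$ apart.

A real function extends from a subset of a metric space with the same Lipschitz constant and the same bound [18]. Let $\bar c_{I,t}$ be such an extension from the union to $V$, or zero if the union is empty. Thus $\bar c_{I,t}/L$ is $8\lambda$-Lipschitz on level-$t$ cells and has absolute value at most $2\lambda\rho^{t-4}\le\rho^{t-3}$.

A *reset cell* is a cell of positive level at which some block fails. For $1\le j\le r$, define
$$\Delta_j=\psi_j+\sum_{I:\,j\in W(I)}\frac{\bar c_{I,j}}{|I|}.$$
Let $F_r=\Delta_r=0$. On a cell of level $j<r$, let $F_j=\Delta_j$ if its parent is a reset cell, and $F_j=\Delta_j+F_{j+1}$ otherwise.

**Lemma 7.** *$F_j$ is $O(B^2\lambda)$-Lipschitz on every level-$j$ cell $V$.*

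*Proof.* Let $j'$ be the level of the lowest proper ancestor of $V$ that is a reset cell, or $\infty$ if there is none. Let $S=(j,j')$. On $V$ we have $F_j=\Delta_j+\sum_{i\in S}\Delta_i$, and $\Delta_j$ is $O(\lambda)$-Lipschitz.

Call a block *inner* if its range is contained in $S$. Call it *partial* if it is not inner but its range meets $S$. There are $O(B)$ partial blocks. A maximal inner block is a child of a partial block or belongs to the top tier, so there are $O(B^2)$ of them.

An inner block $I$ and its descendants do not fail at any cell containing $V$. By (F3), their terms add up to $\Phi_I$ on $V$. By (F2), this function is $\lambda$-Lipschitz there.

The remaining terms belong to partial blocks. The functions $\psi_i$ of a partial tier-$0$ block contribute $O(\sqrt\rho)$. Suppose that a partial block $I$ has a term $\bar c_{I,t}$, $t\in S$, that is nonzero on $V$. Then $I$ fails at no proper ancestor of $V$. Its terms with $t>j+5$ equal $c_{I,t}/L$ on $V$, and together they are $2\lambda$-Lipschitz by (F1) and (F2). Each of its at most five other terms is $8\lambda$-Lipschitz. ∎

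**A benchmark that avoids resets.** Let $M$ attain opt, and put $y_j^*=x-z_j^M$. On a level-$j$ cell, $y_j^*$ is the boundary of the edges of $M$ inside that cell. These edges might concentrate in reset cells, so there we replace them by an average.

For each reset cell $R$, choose a block that fails at $R$, and let $a(R)$ be its first level. On a level-$j$ cell $V$, put $y_j=E_{a(R)}y_j^*$, where $R$ is the lowest reset cell among $V$ and its ancestors. If there is none, put $y_j=y_j^*$. Let $z_j=x-y_j$.

**Lemma 8.** *Both $\mathbb E\,\mathrm{cost}_3(z)$ and $\mathbb E\sum_R\|y_{\mathrm{level}(R)}\|_R$ are $O(\mathbb E\,\mathrm{opt})$, where $R$ ranges over reset cells.*

*Proof.* Let $f_R$ be the flow that puts on each pair in $R$ its probability of belonging to $M$ under $E_{a(R)}$. Let $\mu(p)$ be the length of the edge of $M$ at $p$. The cost $|f_R|$ is at most $\sum_{p\in R}E_{a(R)}\mu(p)$. Since $\delta_I$ is $a$-adapted, (4) gives
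$$\mathbb E\sum_R|f_R|\le\mathbb E\sum_I\langle\delta_I,E_a\mu\rangle=\mathbb E\sum_I\langle\delta_I,\mu\rangle\le2\,\mathbb E\,\mathrm{opt}.$$
This proves the second claim.

To route all differences $y_j-y_{j-1}$, we use each edge of $f_R$ at most twice. One use is at the parent of $R$. The other is at the lowest cell containing the edge, unless a reset cell strictly below $R$ contains it. In that case, it is at the parent of the highest such cell. Similarly, each edge of $M$ is used once. Hence $\mathrm{move}(z)\le d(M)+2\sum_R|f_R|$.

Finally, $|z_j|\le|z_j^M|+\sum_{a<r}E_a|z_j^M|$ pointwise. Thus $\mathbb E\|z_j\|_1\le(r+1)\mathbb E\|z_j^M\|_1$, and the first claim follows from $r\le\rho$. ∎

*Proof of Lemma 3.* We use this $z$ in (2). By the definition of $F_j$, the sum $\sum_j\langle y_j,\Delta_j\rangle$ splits into one term per cell. The term of a level-$j$ cell is $\langle y_j,F_j\rangle$ if it is a reset cell and $\langle y_j-y_{j-1},F_j\rangle$ otherwise, restricted to that cell. Lemmas 7 and 8 therefore give
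$$\mathbb E\sum_j\langle y_j,\Delta_j\rangle\le O(B^2\lambda)\,\mathbb E\,\mathrm{opt}.$$

It remains to pass from $\Delta_j$ to $\psi_j$. For $t\in W(I)$ with $t\ge1$,
$$\mathbb E\langle y_t,\bar c_{I,t}\rangle=\mathbb E\langle E_az_t^M-z_t,\ \bar c_{I,t}\rangle+\mathbb E\langle y_t^*,E_a\bar c_{I,t}\rangle .$$
We divide by $L$ and sum over $I$ and $t$. Since $|\bar c_{I,t}|/L\le\rho^{t-3}$, the first terms total $O(\mathbb E\,\mathrm{opt})$ in absolute value.

For the second terms, fix $p,q$ in one level-$t$ cell, and put $\delta=\delta_I(p)+\delta_I(q)$. Recall that $E_ac_{I,t}=0$. The functions $\bar c_{I,t}$ and $c_{I,t}$ differ on $\{p,q\}$ with conditional probability at most $\delta$. When they differ, either $\bar c_{I,t}$ vanishes on the cell or one of $p,q$ is not tame. By (3) and Cauchy–Schwarz,
$$\frac{|E_a\bar c_{I,t}(p)-E_a\bar c_{I,t}(q)|}{d(p,q)}\le\sqrt{BL\delta}+8\lambda L\cdot\frac{2BL\,(k_t(p)+k_t(q))}{(\lambda L)^2}.$$
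As $BL\le BH_I(p)\le\lambda^2\delta$, the average of the right side over $t\in W(I)$ is $O(\lambda\delta)$. We sum over the edges of $M$ and over $I$. By (4), the second terms total $O(\lambda)\,\mathbb E\,\mathrm{opt}$ in absolute value.

Hence $Q=O(B^2\lambda)\,\mathbb E\,\mathrm{opt}=O(B^4\sqrt\rho)\,\mathbb E\,\mathrm{opt}$. ∎

### 3.3 Cost of rounding to halves

We represent $z_j$ modulo $1$ by a sparse flow and round that flow at a random threshold.

A *circular flow* $g$ is a directed multigraph with edge values in $\mathbb R/\mathbb Z$. Reversing an edge negates its value. Loops and edges of value zero are dropped. The *size* $[t]$ of a value $t$ is its distance from the nearest integer, and $\hat t\in[-\frac12,\frac12]$ is its representative.

Draw $\tau$ uniformly from $[\frac14,\frac12)$, once for the whole instance. Define
$$e_\tau(t)=\begin{cases}\hat t&\text{if }[t]\le\tau,\\ \hat t-\tfrac12\operatorname{sign}\hat t&\text{otherwise.}\end{cases}$$
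This function is odd and is congruent to $t$ modulo $\frac12$. It satisfies $|e_\tau(t)|\le[t]$ and $\mathbb E|e_\tau(t)-e_\tau(t')|\le3[t-t']$. For circular flows in a cell $V$, define the pseudometric
$$\Delta(g,g')=\mathbb E\,\|\partial e_\tau(g)-\partial e_\tau(g')\|_V .$$

Let $\zeta=\rho^{-604}$, $q=\lceil\log_2(1/\zeta)\rceil$ and $\eta=q^{-29}$. Let $\xi=1/\log_2(\rho^r)=\Omega(1/\rho)$ and $\tilde d=d^{1-\xi}$, so that $d/2\le\tilde d\le d$. The potential of a circular flow is
$$\Pi(g)=\sum_e\tilde d(e)\,\omega(g_e),\qquad\omega(t)=[t](1-[t])+\sum_{i=1}^q\min\{[t],2^{-i}\}.$$
The function $\omega$ is strictly concave on $[0,1]$, is $(q+1)$-Lipschitz, and satisfies $\omega(t)\ge[t]$.

**The rounding.** Level-$0$ cells hold empty flows. When a level-$j$ cell $V$ closes, let $g^-$ be the union of its children's flows and an optimal flow with boundary $z_j-z_{j-1}$. Consider all circular flows in $V$ with boundary $z_j$ modulo $1$ and with at most as many edges as $g^-$. By compactness, one of them minimizes $\Pi(g)+\eta\Delta(g,g^-)$. Call it $g_V$, and output
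$$z'_j=z_j-\partial e_\tau(g_V)\quad\text{on }V .$$

This vector is half-integral, and $g_V$ does not depend on $\tau$. The expected movement in $V$ is at most $2\|z_{j-1}-z_j\|_V+\Delta(g_V,g^-)$. Moreover, $\eta\Delta(g_V,g^-)\le\Pi(g^-)-\Pi(g_V)$. The potentials telescope, so
$$\mathbb E\,\mathrm{move}(z')\le\big(2+(q+1)/\eta\big)\,\mathrm{move}(z). \tag{5}$$

To bound $\|z'_j\|_1$, fix $V$ and put $g=g_V$. The *mass* of a vertex $p$ is $|z_j(p)|$, and $\mu$ is the total mass of $V$. By the triangle inequality, every admissible $g'$ satisfies
$$\Pi(g')\ge\Pi(g)-\eta\Delta(g,g'). \tag{6}$$
An edge is *heavy* if its size is at least $\frac14$, and *light* otherwise. We draw two consequences from (6).

**(P1)** *The light edges form a forest $T$.* A sufficiently small push around a light cycle has $\Delta=0$. By strict concavity, one of the two directions would lower $\Pi$.

**(P2)** *Let $e$ be an edge at $p$, and let $e'$ be another edge at $p$ or be absent. The mass of $p$ and the sizes of its other edges sum to more than $[g_e]/\rho^2$.*

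If $e'$ is absent, this follows from flow conservation. Otherwise, suppose that it is false. Direct $e,e'$ as a path through $p$. Let $t_1$ be the value on the shorter edge, $\tilde d_1$ its length, and $t_2$ the value on the longer edge. Then $[t_1-t_2]\le2[t_2]/\rho^2$.

Replace the longer edge by an edge of value $t_2$ between the ends of the path, and give the shorter edge the value $t_1-t_2$. By concavity of $d\mapsto d^{1-\xi}$, the new edge is shorter than the path by at least $\xi\tilde d_1$. Thus $\Pi$ drops by at least $\tilde d_1\big(\xi[t_2]-2(q+1)[t_1-t_2]\big)$, whereas $\Delta\le12\tilde d_1[t_1-t_2]$. This contradicts (6).

**Lemma 9.** *The number $N$ of heavy edges is at most $100\mu/\zeta$.*

*Proof.* Suppose otherwise. We find a subgraph with many cycles and use it to violate (6).

*Finding the subgraph.* Mark the endpoints of heavy edges. Mark at most $\mu/\zeta$ further vertices so that every component of $T$ minus the marked vertices has mass at most $\zeta$. To do so, root the trees and repeatedly mark and cut off a deepest vertex whose remaining subtree has mass above $\zeta$.

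Let $T'$ be the union of the paths of $T$ between marked vertices, and also mark its vertices of degree at least three. The number of marked vertices is $M\le2(2N+\mu/\zeta)\le5N$. They split $T'$ into fewer than $M$ paths.

An edge of $T\setminus T'$ cuts off an unmarked subtree. Its size is at most the mass of that subtree, which is at most $\zeta$. For a vertex $p$ that is marked or lies on $T'$, let $\mu(p)$ be its mass plus the mass of the subtrees hanging from it. Then $\sum_p\mu(p)\le\mu$, and $\mu(p)\le\zeta$ for unmarked $p$.

By (P2), every edge of size at least $\rho^2\zeta$ has both ends marked. At most $M$ of these edges are light. We can therefore choose $\gamma_0=\rho^{3i}\zeta$, with $1\le i\le200$, so that at most $M/200$ edges have size in $[\gamma_0,\rho^3\gamma_0)$.

Let $G_0$ consist of the edges of size at least $\gamma_0$, and let $E\ge N$ be their number. Consider its vertices of degree at most two. At most $M/100$ of them touch an edge of size in $[\gamma_0,\rho^3\gamma_0)$. By (P2), the others satisfy $\mu(p)+\gamma_0\deg_{T'}(p)>\rho\gamma_0$, so there are at most $(\mu/\gamma_0+2M)/\rho$ of them. Altogether there are at most $E/10$ such vertices. Hence $G_0$ has at most $2E/3+E/10$ vertices.

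Let $K=q^3$, and group the edges of $G_0$ by $\lfloor\log_K\tilde d(e)\rfloor$. Delete the groups in the residue class modulo $10$ that has the fewest edges. The rest split into *bands*. Band $s$ has $E_s$ edges, with $\tilde d$-lengths in $[D_s,K^9D_s)$, and all edges of earlier bands are shorter than $D_s/K$. If $\Lambda_s$ is the total length of the earlier bands, then $\sum_s\Lambda_s/D_s\le2E/K$. The cycle space of the remaining graph has dimension at least $0.9E-2E/3-E/10\ge E/8$.

*Pushing flow.* The *class* of an edge is the largest $\gamma\in\{2^{-2},\dots,2^{-q}\}$ not exceeding its size. Let $G_{s,\gamma}$ consist of the earlier bands and the band-$s$ edges of class at least $\gamma$. Let $N_{s,\gamma}$ count its band-$s$ edges of class $\gamma$ that are not bridges. Inserting edges by band, and within a band by decreasing class, shows that $\sum_{s,\gamma}N_{s,\gamma}\ge E/8$.

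Take a uniformly random subgraph of $G_{s,\gamma}$ with all degrees even. It contains each non-bridge with probability $\frac12$. Give it an Eulerian orientation, and push $\pm\gamma$ along it with a random sign. On a pushed edge, the expected change of $\omega$ is:

- at most $(q+1)\gamma$ in any case;
- at most $0$ if its size is at least $\gamma$, by concavity;
- at most $-\gamma/2$ if its class is $\gamma$, because of the terms $\min\{[t],\gamma\}$ and $\min\{[t],2\gamma\}$.

Therefore (6) implies
$$\tfrac14N_{s,\gamma}D_s\le(q+1)\Lambda_s+6\eta\,(\Lambda_s+K^9D_sE_s).$$
Dividing by $D_s$ and summing over $s$ and $\gamma$ gives $E/8\le O(q^2/K+q\eta K^9)E=O(E/q)$. This is false for large $n$. ∎

*Proof of Lemma 4.* The vector $Z=z_j-\partial\hat g$ on $V$ is integral, and its $\ell_1$-distance from $z'_j$ on $V$ is at most $N$. Let $U$ consist of its support and the endpoints of heavy edges, so $|U|\le\|Z\|_1+2N$.

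Remove at most $|U|$ edges of $T$ so that each component contains at most one vertex of $U$. Summing $Z$ over each component gives $\|Z\|_1\le\mu+|U|/2+N$. Hence $\|Z\|_1\le2\mu+4N$. By Lemma 9, $\|z'_j\|_1\le\rho^{605}\|z_j\|_1$, and in particular $z'_r=0$. Together with (5), this proves the lemma. ∎

### 3.4 Cost of rounding to integers

We connect the non-integral points of $z'_j$ by paths and send half a unit along each edge. The difficulty is to choose directions that remain consistent when paths merge. Put
$$C=\mathrm{cost}_k(z'),\qquad \ell_j=\rho^{j-k-1},\qquad c=k+2 .$$

**Edges.** Each level-$j$ cell $V$ holds an edge set $J_V$ whose odd-degree vertices are the non-integral points of $z'_j$ in $V$. Let $J_j$ be the union of these sets, with $J_0=\emptyset$. When $V$ closes, we proceed as follows.

1. Let $K_V$ be the multiset union of the children's edges and an optimal integral flow for $2(z'_{j-1}-z'_j)$.
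2. Look for a cycle on points of $V$ whose edges from $K_V$ are, in total, more than twice as long as its other edges. While one exists, replace the former edges by the latter.
3. Cut $K_V$ into paths at all vertices of degree other than two. Cut these paths into *stretches*. An edge longer than $\ell_j$ is its own stretch. Each remaining run is cut greedily into stretches of length between $\ell_j$ and $2\ell_j$, and possibly one shorter stretch.
4. Obtain $J_V$ by replacing each stretch with its *chord*, the edge between its ends.

Step 2 terminates because it shortens $K_V$. Afterwards $K_V$ is a forest, and distances within each tree are at most twice those in $d$. Its leaves are non-integral points, so level $j$ has $O(\|z'_j\|_1)$ paths. In particular, $J_r=\emptyset$.

An edge is *born* when it comes from the flow in step 1 or is added in step 2. Each swap gains more length than it adds, so the total length born is at most $4C$. Thus $|J_j|=O(\|z_j'\|_1+C/\ell_j)$. Since $r\le\rho$,
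$$\sum_j\ell_{j-1}|J_j|=O(C). \tag{7}$$

To track lengths, let each edge carry a set of *threads* whose measure is its length. A born edge carries new threads. A chord carries a subset of the threads of its stretch. Threads that are not passed on *die*.

Given an orientation $\vec J_j$, we output the integral vector $z''_j=z'_j+\frac12\partial\vec J_j$. A thread *flips at level $j$* if it has edges in both $J_{j-1}$ and $J_j$, and they point in opposite directions along the stretch. Directing a stretch like its chord gives it the same boundary as the chord. Together with (7), this shows that
$$\mathrm{cost}_{k+2}(z'')\le O(C)+\sum_j(\text{measure of the threads that flip at level }j). \tag{8}$$

**Lemma 10.** *We can assign to each level-$b$ cell $A$ at most one edge of $J_{b+c}$, its* host*, that arises from an edge of $J_A$ by taking chords, so that the following holds. Call a thread of $J_A$* regular at level $b$ *if the host of $A$ carries it. The measure of irregular threads, summed over all $b$, is $O(C)$.*

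*Proof.* Let $j=b+c$, so $\ell_{j-1}=\rho^b$. Threads that die by level $j$ contribute $O(C)$ in total. This also covers the case $j>r$.

Let $V$ be the level-$j$ cell containing $A$. An *$A$-edge* is an edge of $K_V$ that carries a thread of $J_A$. Its ends are within $\sum_{i<j}2\ell_i\le4\rho^b$ of $A$. Thus all ends of $A$-edges are within $\delta=9\rho^b$ of each other.

For the analysis, add *connectors* to $K_V$ greedily. A connector joins vertices of different trees if they are within distance $\delta$ in $d$ and their current graph distance exceeds $\rho^{b+2}$.

There are at most twice as many connectors as trees. Otherwise, contract the trees. The resulting multigraph has a subgraph of minimum degree three, and hence a cycle of $O(\rho)$ connectors. The corresponding cycle before contraction is longer than $\rho^{b+2}$, by the choice of its last connector. Its connectors have total length $O(\rho^{b+1})$, which contradicts step 2.

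Call an $A$-edge *bad* if, in its tree, it is within $2\delta$ of the end of a stretch or within $\rho^{b+2}$ of the end of a connector. Over all cells $A$ of level $b$, the bad edges have total length
$$O\big(\ell_{j-1}|J_j|+\rho^{j-k}\|z'_j\|_1\big).$$
By (7), this sums to $O(C)$. If some $A$-edge is not bad, then all $A$-edges lie in its tree, within distance $2\delta$ of it, and hence in its stretch. The chord of that stretch is the host of $A$. ∎

**Frames and jobs.** A *frame* is a real function $\theta$ on requests. It directs every edge towards the larger value, with ties broken by arrival order.

Add levels above $r$, each with one cell and no edges. A *job of rank $l\le h$* is a pair $X=(I,A)$. Here $I=(a,b]\subseteq(0,B^h]$ has length $B^l$, $a$ is a multiple of $B^l$, and $A$ is a level-$b$ cell. Its *subjobs* are the jobs of rank $l-1$ whose intervals and cells lie in $I$ and $A$. Its threads are those carried by $J_a,\dots,J_b$ inside $A$, and $\mathrm{mass}(X)$ is their measure.

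A job receives a *default frame* $\theta$. It must orient $J_a,\dots,J_b$ inside $A$ online, using $\theta$ at levels $a$ and $b$. It pays for the flips at levels in $I$. A job of rank $0$ has no choices. The rounding algorithm is the job of rank $h$ with any default frame.

Let $\nu=\ell_b/\rho^2$ and $N_0=\rho^{2k+7}$, and let $A^+$ be the level-$(b+c)$ ancestor of $A$. Consider the level-$b$ cells in $A^+$, in the order in which their jobs with interval $I$ reach mass $\nu$. The first $N_0$ of them become *candidates* at those moments. Each candidate makes the frame $d(s,\cdot)$ available to $X$, where $s$ is its first request.

For a job of positive rank and a frame $\theta'$, strategy $S(\theta')$ runs all subjobs with default $\theta'$. It copies their orientations, except that it uses $\theta$ at levels $a$ and $b$. The *price* of $S(\theta)$ is its cost so far. The price of any other strategy is its cost so far plus the mass of the job so far. Prices include the cell currently being processed. The job simulates $S(\theta)$ and the strategy of every available frame from the beginning.

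The job follows $S(\theta)$ while its price is zero, and then works in phases. A phase sets its *budget* to the larger of the least current price and twice the previous budget, which is initially zero. It orders the currently available strategies at random and always follows the first one whose price is within the budget. It ends when there is none.

**Lemma 11.** *Fix the randomness of the simulated strategies. Suppose that $P$ bounds both the final price of $S(\theta')$ and the price of $S(\theta)$ before $\theta'$ becomes available. Then the job pays $O(\log\rho)P$ in expectation.*

*Proof.* The least price never exceeds $P$. A phase with budget at least $P$ cannot end before $\theta'$ is available, and it never ends if it includes $S(\theta')$. Budgets are therefore at most $4P$.

The strategies followed in a phase are records of a random permutation, so their expected number is $O(\log N_0)$. A switch causes extra flips of measure at most the mass seen before it. One of the two strategies involved is not $S(\theta)$, so this mass is within the budget. Each strategy followed thus costs at most twice the budget. Budgets grow geometrically, and the claim follows. ∎

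**A good frame for each job.** A thread of $X$ is *ordinary* if it is alive and regular at level $b$, $\mathrm{mass}(X)\ge\nu$, and at most $N_0$ jobs with interval $I$ in $A^+$ reach mass $\nu$. All other threads of $X$ are *exceptional*.

If $X$ has an ordinary thread, then $A$ is a candidate. In that case, let $\theta_X$ be the frame of the earliest candidate with the same host as $A$. Before this frame is available, the job has mass below $\nu$, so $S(\theta)$ has price at most $r\nu$.

Let $\mathrm{err}(X)$ be the measure of the exceptional threads. If $\theta_X$ is defined, add to it $r\nu$ and the measure of the ordinary threads that flip in $I$ when all edges are directed by $\theta_X$.

**Lemma 12.** *The sum of $\mathrm{err}(X)$ over all jobs is $O(C)$.*

*Proof.* It suffices to consider one rank. Dead and irregular threads contribute $O(C)$ by Lemma 10. A job with a regular thread has $J_A\ne\emptyset$. By (7), the terms $r\nu$ and the regular threads of jobs with mass below $\nu$ also contribute $O(C)$.

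Suppose that more than $N_0$ jobs in $A^+$ reach mass $\nu$. Their total mass is at least $N_0\nu=\rho^{b+c+2}$, while the host of $A^+$ has length at most $2\rho^{b+c+1}$. So at least half of this mass dies in $(a,b+c]$ or is irregular at level $b+c$. These jobs contribute $O(C)$ as well.

Finally, fix $I$ and a host $e$, and let $\theta=d(s,\cdot)$ be its frame. Expand $e$ into a walk by recursively replacing chords of levels above $a$ with their stretches. The length of this walk is $d(e)+\mathrm{exc}(e)$, where $\mathrm{exc}(e)$ is the measure of its threads that die in $(a,b+c]$.

Choose a position $v$ on the walk that is an end of a level-$b$ edge in the cell of $s$. Then $\theta(v)\le\rho^b$. The increases of $\theta$ from $v$ to the two ends of the walk therefore sum to at least $d(e)-2\rho^b$.

Every edge of level in $[a,b]$ that occurs in the expansion corresponds to a subwalk on one side of $v$. Call it *wrong* if $\theta$ directs it towards $v$. The maximal wrong subwalks are disjoint, and $\theta$ has no net increase along any of them. Their total length is thus at most $\mathrm{exc}(e)+2\rho^b$. Every thread of $e$ that flips in $I$ lies on one of them. As $\rho^b=\ell_{b+c-1}$, (7) bounds the sum over $e$ and $I$ by $O(C)$. ∎

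*Proof of Lemma 5.* Let $f(X,\theta)$ be the expected payment of job $X$ with default $\theta$. Let $w(X,\theta)$ be the measure of its threads that flip at least once in $I$ when all edges are directed by $\theta$. Let $\mathrm{Err}(X)$ be the sum of $\mathrm{err}$ over $X$ and its descendants.

For a suitable $\alpha=O(\log\rho)$ and $\beta_l=B(\log\rho)^{O(l+1)}$, we prove by induction on the rank $l$ that
$$f(X,\theta)\le\beta_l\big(w(X,\theta)+\mathrm{Err}(X)\big), \tag{9}$$
$$f(X,\theta)\le\alpha\,\mathrm{mass}(X)+\beta_l\,\mathrm{Err}(X). \tag{10}$$
For rank $0$, both follow from $f=w\le\mathrm{mass}$.

Let $X'=((a',b'],A')$ be a subjob of $X$. Call it *spoiled* if a thread of the host of $A'$ flips under $\theta$ at a level in $(b'+c,b]$.

For spoiled subjobs, we use (10). Their ordinary threads share that host, so each of them either flips in $I$ or dies by level $b$. Every thread belongs to at most $B$ subjobs.

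For the other subjobs, we use (9). An ordinary thread counted in $w(X',\theta)$ has its last flip within $I$ at a level in $(a',b'+c]$. It is therefore counted at most $c+1$ times. Altogether, for every frame $\theta$,
$$\sum_{X'}f(X',\theta)\le O(\beta_{l-1}+\alpha B)\big(w(X,\theta)+\mathrm{Err}(X)\big). \tag{11}$$

Take $\beta_l$ to be a sufficiently large constant times $(\beta_{l-1}+\alpha B)\log\rho$. Lemma 11 with $\theta'=\theta$, together with (11), gives (9). If $X$ has no ordinary thread, then $w(X,\theta)\le\mathrm{err}(X)$, and the same bound gives (10).

Otherwise, apply Lemma 11 with $\theta'=\theta_X$. The expected final price of this strategy is at most $3\,\mathrm{mass}(X)+\sum_{X'}f(X',\theta_X)$. Since $r\nu+w(X,\theta_X)\le\mathrm{err}(X)$, (11) again gives (10).

The job of rank $h$ has mass at most $4C$. The lemma now follows from (8), (10) and Lemma 12. ∎

### 3.5 The competitive ratio

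We return from the layered game to real time.

**Lemma 13.** *For constant $k$, moving tokens according to $z''$ has expected cost $O(\log\rho)\,\mathrm{cost}_k(z'')$, plus $2$ per request.*

*Proof.* Let $S$ be the sum of (1) over all $i$ and all windows. The moves cost at most $\mathrm{move}(z'')+2S$.

Request $p$ waits at most $2$ until $T_0(p)$. The interval $[T_i(p),T_{i+1}(p))$ has length at most $2^{i+1}$. During it, the token count at $p$ is $Y_i(p)$, apart from units that were moved early. Only units of the flow $z''_{j(i-1)}\to z''_{j(i)}$ can be moved early, and for each of them $\mathbb E|T_i(p)-T_i(q)|=|t_p-t_q|\le d(p,q)$. The remaining expected waiting cost is thus at most $2\,\mathbb ES+\mathrm{move}(z'')$.

To bound $\mathbb ES$, fix $i$ with $j=j(i)<r$, and let $j'=\min\{j+k+1,r\}$. Take the flows leading from $z''_j$ to $z''_{j'}$, and apply only the units whose ends share a window. This gives a feasible choice of $Y_i$. A unit between $p$ and $q$ is omitted with probability at most $d(p,q)/2^i$.

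Hence the expected sum of (1) for this $i$ is at most three times the cost of these flows, plus $2^i\|z''_{j'}\|_1\le\rho^{j'-k}\|z''_{j'}\|_1$. Each $j$ arises from $O(\log\rho)$ values of $i$, which proves the lemma. ∎

**Lemma 14.** *There is a function $R(n)=B^5\sqrt\rho\,(\log\rho)^{O(1)}$ with the following property. On an input with at most $n$ requests and $\mathrm{OPT}\le G$, with probability at least $\frac12$ a run does not abort and costs at most $R(n)G$.*

*Proof.* In the units of the run, an optimal matching $M$ has $d(M)\le2n$. For a pair $p,q$, consider the first ball at level $j$ that contains one of them. The exponential distribution is memoryless, and a radius is capped with probability $n^{-10}$. So the pair has different $j$-centers with probability at most
$$20\ln n\cdot d(p,q)/\rho^j+n^{-9}=O(\rho^{1-j})\,d(p,q).$$
Summing over higher levels gives the same bound for lying in different level-$j$ cells.

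Consequently, with probability $1-o(1)$, every edge of $M$ lies in one level-$r$ cell. All these cells are then layered instances. Moreover,
$$\mathbb E\sum_{j=1}^r\rho^{j-2}\|z_j^M\|_1=O(r/\rho)\,d(M)=O(n).$$
Conditioned on that event, the values opt of these instances sum to $O(n)$ in expectation. By Lemmas 3, 4, 5 and 13, the run has expected cost $B^5\sqrt\rho\,(\log\rho)^{O(1)}n$, in units of $G/n$. Markov's inequality completes the proof. ∎

*Proof of Theorem 1.* While the algorithm is idle, the partial matching defining $g(t)$ is empty. The waiting cost of this period is therefore at most OPT.

Consider an epoch with parameters $(n,G)$ that ends at time $t$. Take the requests that arrived before $t$ and an optimal partial matching of them. For each unmatched request, add an opposite request at the same location at time $t$. The resulting input has at most $n$ requests and optimum at most $G$, and runs cannot distinguish it from the real input before time $t$. For the last epoch, take the real input itself.

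By Lemma 14, each fresh run survives the whole epoch with probability at least $\frac12$. An adopted run costs at most $2R(n)G$, including the cost of undoing it. The epoch thus has expected cost at most $4R(n)G$.

The guess $G$ grows geometrically and never exceeds $2\,\mathrm{OPT}$. The guess $n$ changes $O(\log\log n)$ times, and its final value is $O(m^2)$. By Observation 2, the competitive ratio is
$$O(R(n)\log\rho)=O(B^6\sqrt\rho)=O(\log^{1/2+6/h}m).$$
It remains to choose $h\ge6/\varepsilon$. ∎

## 4 Flattening random functions (proof of Lemma 6)

We use two classical results.

- **Johnson–Lindenstrauss [15].** For $\kappa\ge1$, any $2^\kappa$ points of a Hilbert space admit a map to $\mathbb R^{O(\kappa)}$ that multiplies each distance by a factor in $[\frac12,1]$.
- **Kirszbraun [16].** A Lipschitz map from a subset of a Hilbert space to a Hilbert space extends to the whole space with the same Lipschitz constant.

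*Proof of Lemma 6.* Rescale so that $\sigma=u=1$. Let $\mathcal H\subseteq L^2$ be the span of the values of $\Psi$. We view $\Psi$ as a $1$-Lipschitz map from $V$ to $\mathcal H$. Let $\kappa$ range over $1,2,4,\dots$, up to the first value that is at least $1+\rho$, and put $S_\kappa=\{p:k(p)\le\kappa\}$.

*One value of $\kappa$.* Let $N_\kappa$ be a maximal subset of a nonempty $S_\kappa$ with pairwise distances above $2$. The unit balls around its points are disjoint, so $|N_\kappa|\le2^\kappa$.

Apply the Johnson–Lindenstrauss lemma to $\Psi(N_\kappa)$, and extend both the map and its inverse. For some $D=O(\kappa)$, we obtain a $1$-Lipschitz map $A:\mathcal H\to\mathbb R^D$ and a $2$-Lipschitz map $T_0:\mathbb R^D\to\mathcal H$ such that $T_0\circ A$ fixes $\Psi(N_\kappa)$. With $g$ a standard Gaussian vector, define
$$T(y)=\mathbb E_g\,T_0(y+g/\sqrt D),\qquad\Psi_\kappa=T\circ A\circ\Psi .$$
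Then $\Psi_\kappa$ is $2$-Lipschitz into $\mathcal H$, and
$$\|\Psi_\kappa(p)-\Psi(p)\|_{L^2}\le2+3\,d(p,N_\kappa). \tag{12}$$

Fix an outcome $\omega$ of the probability space. Shifting the Gaussian density and applying Cauchy–Schwarz gives
$$|\nabla T(y+v)(\omega)|^2\le e^{D|v|^2}\,\mathbb E_g|\nabla T_0(y+g/\sqrt D)(\omega)|^2 .$$
Each of the $D$ partial derivatives of $T_0$ has $L^2$-norm at most $2$. The last expectation therefore has mean at most $4D$ over $\omega$. The map $A\circ\Psi$ is deterministic and $1$-Lipschitz. Hence, whenever $\kappa\le2k(p)$,
$$\big\|\mathrm{Lip}\big(\Psi_\kappa\,|\,\mathrm{Ball}(p,1/\sqrt{k(p)})\big)\big\|_{L^2}=O(\sqrt\kappa). \tag{13}$$

*Combining the values.* Let $\chi_\kappa(p)$ be $2-d(p,S_\kappa)$ clipped to $[0,1]$. It is zero if $S_\kappa$ is empty, and we put $\chi_{1/2}=0$. The weights $w_\kappa=\chi_\kappa-\chi_{\kappa/2}$ are non-negative, are $2$-Lipschitz, and sum to one. Define
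$$\Psi'=\sum_\kappa w_\kappa\Psi_\kappa=\Psi+\sum_\kappa w_\kappa(\Psi_\kappa-\Psi).$$
On the support of $w_\kappa$, the right side of (12) is $O(1)$. This proves property 2. It also shows that each of the $O(\log\rho)$ summands on the right is $O(1)$-Lipschitz into $\mathcal H$, which proves property 1.

For property 3, let $U=\mathrm{Ball}(p,1/\sqrt{k(p)})$. Since $\chi_\kappa=1$ on $U$ for every $\kappa\ge k(p)$, only weights with $\kappa\le2k(p)$ can be nonzero there. Write
$$\Psi'-\Psi(p)=\sum_\kappa w_\kappa\big(\Psi_\kappa-\Psi(p)\big).$$
For each outcome, the Lipschitz constant of the $\kappa$-th summand on $U$ is at most $3\,\mathrm{Lip}(\Psi_\kappa|U)+2|\Psi_\kappa(p)-\Psi(p)|$. If $w_\kappa$ is nonzero somewhere on $U$, then $d(p,N_\kappa)\le5$. By (12) and (13), this bound then has $L^2$-norm $O(\sqrt\kappa)$. Summing over the powers of two up to $2k(p)$ gives $O(\sqrt{k(p)})$. ∎

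## 5 Conclusions

The randomized competitive ratio of MBPMD is $(\log m)^{1/2+o(1)}$. The lower bound of [3] is proved on a line, so arbitrary unknown metric spaces are no harder than the line, up to lower-order factors.

Our proof leaves several questions open. It uses randomness, and $O(\log m)$ [17] remains the best deterministic bound. The fractional algorithm is the solution of a very large linear program, and an efficient replacement would be valuable. Finally, our bound depends on the number of requests. We have not shown the analogous bound in terms of the number of points for arbitrarily long inputs.

## References

1. E. Acerbi, N. Fusco. Semicontinuity problems in the calculus of variations. *Arch. Rational Mech. Anal.* 86, 1984.
2. S. Ahmadian, S. Chawla, R. Kumar, M. Purohit, S. Zhang. A general framework for matching with delays. arXiv:2610.21285, 2026.
3. I. Ashlagi, Y. Azar, M. Charikar, A. Chiplunkar, O. Geri, H. Kaplan, R. Makhijani, Y. Wang, R. Wattenhofer. Min-cost bipartite perfect matching with delays. *APPROX*, 2017.
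4. Y. Azar, A. Broder, M. Manasse. On-line choice of on-line algorithms. *SODA*, 1993.
5. Y. Azar, A. Chiplunkar, H. Kaplan. Polylogarithmic bounds on the competitiveness of min-cost (bipartite) perfect matching with delays. arXiv:1610.05155, 2016.
6. Y. Azar, A. Jacob-Fanani. Deterministic min-cost matching with delays. arXiv:1806.03708, 2018.
7. Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. *FOCS*, 1996.
8. M. Bienkowski, A. Kraska, H.-H. Liu, P. Schmidt. A primal-dual online deterministic algorithm for matching with delays. *WAOA*, 2018.
9. M. Bienkowski, A. Kraska, P. Schmidt. A match in time saves nine: deterministic online matching with delays. arXiv:1704.06980, 2017.
10. L. Deryckere, S. W. Umboh. Online matching with set and concave delays. arXiv:2211.02394, 2022.
11. M. Dufay, R. Wattenhofer. A deterministic polylogarithmic competitive algorithm for matching with delays. *SODA*, 2026.
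12. Y. Emek, S. Kutten, R. Wattenhofer. Online matching: haste makes waste! *STOC*, 2016.
13. J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. *J. Comput. Syst. Sci.* 69, 2004.
14. E. N. Gilbert. Minimum cost communication networks. *Bell Syst. Tech. J.* 46, 1967.
15. W. B. Johnson, J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. *Contemp. Math.* 26, 1984.
16. M. D. Kirszbraun. Über die zusammenziehende und Lipschitzsche Transformationen. *Fund. Math.* 22, 1934.
17. T.-W. Kuo. A deterministic $O(\log m)$-competitive algorithm for online minimum cost bipartite matching with delays. arXiv:2611.01553, 2026.
18. E. J. McShane. Extension of range of functions. *Bull. Amer. Math. Soc.* 40, 1934.
19. S. Raghvendra. A robust and optimal online algorithm for minimum metric bipartite matching. *APPROX*, 2016.
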